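\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\Gamma}
\newcommand{\Gn}{\Gamma_n}
\newcommand{\cc}{\mathfrak c}
\newcommand{\CM}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bR}{\mathbf R}
\newcommand{\fN}{\mathfrak N}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ext}{{\textstyle\bigwedge}}
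\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The McKay correspondence for symplectic orbifolds]
{Calogero-Moser spaces and the derived McKay correspondence for symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the derived McKay correspondence for every orbifold whose stabilizers are symplectic: each projective crepant resolution is derived equivalent to the orbifold, by a canonical kernel. The proof rests on an extension of Kronheimer's construction of ALE spaces to an arbitrary finite group $G\subset Sp(V)$. A trace identity shows that suitably polystable $G$-constellations solve an overdetermined system of hyperk\"ahler equations. They can therefore be rotated into modules over a symplectic reflection algebra, without changing the dimensions of Ext groups. We deduce that every projective crepant resolution of $V/G$ is a fine moduli space of $G$-constellations, and that it is a hyperk\"ahler rotation of a Calogero-Moser space. For wreath products the stability parameters are sums of Jucys-Murphy elements and of class functions on the factors. The method also gives short characteristic zero proofs of the theorems of Bezrukavnikov-Kaledin and Haiman.
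\end{abstract}

\maketitle

\section{Introduction}

The class algebras of the wreath products $\Gn=\G^n\rtimes S_n$ of a finite group $\G$, taken for all $n$ together, form a Fock space \cite{Wa1}. Wang \cite{Wa3} showed that convolution with Jucys-Murphy elements produces an action of a $\mathcal W_{1+\infty}$ algebra on this space. These structures run parallel to those on Hilbert schemes of points, and a recurring theme of \cite{Wa2, Wa3} is that the two pictures should be connected directly. Suppose that $\G$ acts on a surface $S$ with stabilizers in $SL_2$. Then a Hilbert scheme is one of the crepant resolutions of $S^n/\Gn$, and the connection is a case of the McKay correspondence. In its categorical form (cf. \cite{Re}), the correspondence predicts an equivalence
\begin{equation} \label{eq:mckay}
 D^b(Y)\simeq D^b(\cX)
\end{equation}
of bounded derived categories of coherent sheaves, whenever $Y$ is a crepant resolution of the coarse space of a Gorenstein orbifold $\cX$.

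Wreath products are the basic examples of orbifolds with symplectic stabilizers. Other examples are the finite symplectic quotients of holomorphic symplectic varieties (cf. e.g. \cite{FTV, FF}). In this setting, Bridgeland, King and Reid \cite{BKR} proved \eqref{eq:mckay} when $Y$ is the $G$-Hilbert scheme. Haiman's $n!$ theorem \cite{Ha} says that the Hilbert scheme of points on a surface is of this kind. Bezrukavnikov and Kaledin \cite{BK} proved \eqref{eq:mckay} for all projective crepant resolutions of a linear quotient $V/G$, by quantization in characteristic $p$. Kaledin \cite{Ka2} extended this method to arbitrary symplectic resolutions, \'etale locally on the base. These local equivalences involve choices, and to our knowledge the global statement has remained open.

In this paper we prove \eqref{eq:mckay} for \emph{every orbifold with symplectic stabilizers and every projective crepant resolution of it} (cf. Theorem~\ref{th:global}). The kernel is the reflexive hull of the structure sheaf of the reduced fiber product. No classification of groups is used, and we work in characteristic zero throughout.

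The source of this result is a local theorem. For $G\subset SL_2$, Kronheimer \cite{Kr} constructed the minimal resolution of $\C^2/G$ as a hyperk\"ahler quotient. In one complex structure it parametrizes $G$-constellations, and in another it is a smooth affine deformation of $\C^2/G$. When $\dim V>2$, constellations can still be parametrized by a K\"ahler quotient \cite{SI}, but the equations defining them are no longer moment map equations. We show that the hyperk\"ahler symmetry survives nevertheless, provided that the stability parameter is supported on symplectic reflections. For wreath products a hyperk\"ahler description has long been available through a different space, the quiver variety of the McKay graph of $\G$ (cf. \cite{Wa2, Go, BC}). The construction given here applies to all $G$, and its tautological bundle is the kernel of the equivalence.

The paper is organized as follows. In Section~\ref{sec:sra} we review the symplectic reflection algebras $H_c$, the Calogero-Moser spaces $\CM_c$, and King's moduli spaces $\M_\theta$ of stable constellations.

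Section~\ref{sec:harmonic} contains the main idea. King's moment map equation is the trace of an equation with values in $\ext^2V^*$. We prove that this trace implies the whole equation (cf. Theorem~\ref{th:harmonic}). This is a finite-dimensional counterpart of Verbitsky's theorem \cite{Ve} on hyperholomorphic bundles, which is our model for this section. As a consequence, $\theta$-polystable constellations correspond bijectively to semisimple $H_\theta$-modules affording the regular representation of $G$. Corresponding modules have Ext groups of the same dimensions (cf. Theorem~\ref{th:rotation}).

In Section~\ref{sec:moduli} we assume that $\CM_\theta$ is smooth. The Ext groups over $H_\theta$ are then known. We deduce that $\M_\theta$ is a crepant resolution of $V/G$, that it is derived equivalent to $[V/G]$, and that it is a hyperk\"ahler rotation of $\CM_\theta$ (cf. Theorem~\ref{th:moduli}).

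In Section~\ref{sec:orbifold} we show that every projective crepant resolution of $V/G$ arises in this way (cf. Theorem~\ref{th:all}). This is the symplectic analogue of a theorem of Craw and Ishii \cite{CI} on abelian threefold quotients. Moreover $\theta$ can be chosen so that the tautological bundle depends on the resolution alone. The local equivalences then glue. Section~\ref{sec:applications} returns to wreath products and Hilbert schemes.

\section{Symplectic reflection algebras and constellations}
\label{sec:sra}

\subsection{The algebras $H_c$}

Let $(V,\omega)$ be a complex symplectic vector space of dimension $2r$ and let $G\subset Sp(V)$ be finite. We identify $V$ with $\Spec S(V)$ by means of $\omega$, and put
$$A=S(V)\rtimes G,\qquad X=V/G=\Spec S(V)^G.$$
Thus finitely generated $A$-modules are $G$-equivariant coherent sheaves on $V$.

Let $\cS$ be the set of symplectic reflections in $G$, that is, of elements $s$ such that $V^s$ has codimension $2$. Let $p_s$ be the projection onto $(1-s)V$ along $V^s$, and put $\omega_s(v,w)=\omega(p_sv,p_sw)$. Denote by $\cc$ the space of conjugation invariant functions $\cS\to\C$. For $c\in\cc$, the algebra $H_c$ is the quotient of $T(V)\rtimes G$ by the relations
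$$[v,w]=\sum_{s\in\cS}c(s)\,\omega_s(v,w)\,s,\qquad v,w\in V.$$
We have $H_0=A$, and $H_{\la c}\cong H_c$ for $\la\ne0$. The spectrum $\CM_c$ of the center of $H_c$ is called the Calogero-Moser space. We shall use the following two theorems.

\begin{theorem}[{\cite[Theorems 1.3, 1.5, 1.7, 3.1]{EG}}] \label{th:EG}
The filtration with $\deg V=1$ and $\deg G=0$ satisfies ${\rm gr}\,H_c=A$, and $\CM_c$ is an irreducible variety of dimension $2r$. If $\CM_c$ is smooth, then $H_c$ is Morita equivalent to its center, and every simple $H_c$-module is isomorphic to $\C G$ as a $G$-module.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.21]{GK}}] \label{th:GK}
If $X$ has a projective crepant resolution, then $\CM_c$ is smooth for all $c$ in a nonempty Zariski open subset of $\cc$.
\end{theorem}

Since $G$ lies in a maximal compact subgroup of $Sp(V)$, there is an antilinear map $J:V\to V$ commuting with $G$ such that
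$$J^2=-1,\qquad \omega(Jv,Jw)=\overline{\omega(v,w)},\qquad |v|^2:=\omega(v,Jv)>0\quad(v\ne0).$$
Fix an orthonormal basis of $V$ of the form $e_1,\dots,e_r,f_1,\dots,f_r$ with $f_i=Je_i$. Then $\omega=\sum_i e^i\wedge f^i$ in the dual basis. We write $(v_a)$ for the whole basis and $(v^a)$ for its dual.

\subsection{The Koszul complex}

For a finite-dimensional $G$-module $M$ we work in the graded algebra $\ext^\bullet V^*\otimes\End M$. The trace on $\End M$ gives a map $\tr$ from this algebra to $\ext^\bullet V^*$, which vanishes on graded commutators. Put
$$\bR(M)=(V^*\otimes\End M)^G,\qquad \ka_c=\sum_{s\in\cS}c(s)\,\omega_s\otimes s.$$
For $B,C\in\bR(M)$ we write $[B,C]=BC+CB$. Since $B^2(v,w)=[B(v),B(w)]$, an $H_c$-module structure on $M$ is the same as an element $B\in\bR(M)$ with $B^2=\ka_c$. For two $G$-modules $M,N$ put
$$C^\bullet(M,N)=\big(\ext^\bullet V^*\otimes\Hom(M,N)\big)^G.$$

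\begin{lemma} \label{lem:reflection}
Let $c\in\cc$.
\begin{enumerate}
\item[(i)] $\tr([B,C]\,\ka_c)=0$ in $\ext^4V^*$ for all $B,C\in\bR(M)$.
\item[(ii)] $\ka_cf=f\ka_c$ for all $f\in C^\bullet(M,N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in\cS$ let $I_s\subset\ext^\bullet V^*$ be the ideal generated by the two-dimensional space $(V/V^s)^*$. The form $\omega_s$ spans $\ext^2(V/V^s)^*$, so $\omega_s\wedge I_s=0$.

By polarization it is enough to prove (i) for $B=C$. If $w\in V^s$, then $B(w)$ commutes with $s$, and hence $\tr([B(v),B(w)]\,s)=0$ for all $v$. Thus the $2$-form $\tr(B^2s)$ lies in $I_s$, and $\omega_s\wedge\tr(B^2s)=0$. This proves (i).

For (ii), the invariance of $f$ gives $s\circ f-f\circ s=(s^*f-f)\circ s$, where $s^*$ denotes pullback of forms. As $s^*$ is the identity modulo $I_s$, this expression is killed by $\omega_s$.
\end{proof}

\begin{proposition} \label{prop:koszul}
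Let $(M,B_M)$ and $(N,B_N)$ be $H_c$-modules, with $M$ finite-dimensional. The operator
$$d_Bf=B_Nf-(-1)^{\deg f}fB_M$$
on $C^\bullet(M,N)$ has square zero, and its cohomology is $\Ext^\bullet_{H_c}(M,N)$.
\end{proposition}

\begin{proof}
We have $d_B^2f=\ka_cf-f\ka_c=0$ by Lemma~\ref{lem:reflection}(ii), whose proof does not require $N$ to be finite-dimensional. The operator $d_B$ is natural in $N$. It therefore comes from a complex of projective modules $H_c\otimes_{\C G}(\ext^\bullet V\otimes M)$, which is augmented to $M$. Filter this complex by $\deg V=1$ and $\deg M=0$. By Theorem~\ref{th:EG} the associated graded complex is the Koszul resolution $S(V)\otimes\ext^\bullet V\otimes M$. Hence the complex is a resolution of $M$.
\end{proof}

\subsection{Stability}

Let $P$ run over the pointwise stabilizers of the subspaces $V^s$, $s\in\cS$. Each $P$ is a finite subgroup of $SL(V/V^P)\cong SL_2$, and $\cS$ is the disjoint union of the sets $P\setminus\{1\}$. For $\theta\in\cc$, a $G$-module $N$ and a $P$-module $W$, put
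$$\theta(N)=\sum_{s\in\cS}\theta(s)\tr(s|N),\qquad
\theta_P(W)=\sum_{s\in P\setminus\{1\}}\theta(s)\tr(s|W).$$
Then $\theta(N)=\sum_P\theta_P(N)$, $\theta(\C G)=0$, $\theta_P(\C P)=0$, and
\begin{equation} \label{eq:induce}
 \theta(\Ind_P^GW)=[G:P]\,\theta_P(W).
\end{equation}
The function $\theta$ is determined by the numbers $\theta_P(\rho)$, where $\rho$ runs over the nontrivial irreducible $P$-modules. Every collection of numbers invariant under conjugation of the pairs $(P,\rho)$ occurs. Let $\cc_\Q$ be the $\Q$-form of $\cc$ on which all these numbers are rational, and let $\cc^+\subset\cc_\Q$ be the cone on which they are all positive. Put $c^*(s)=\overline{c(s^{-1})}$ for $c\in\cc$. Then $\theta^*=\theta$ for $\theta\in\cc_\Q$.

Let $\theta\in\cc_\Q$. A finite-dimensional $H_c$-module $M$ with $\theta(M)=0$ is \emph{$\theta$-semistable} (resp. \emph{$\theta$-stable}) if $\theta(N)\ge0$ (resp. $\theta(N)>0$) for all proper nonzero submodules $N$. It is \emph{$\theta$-polystable} if it is a direct sum of $\theta$-stable modules. For $\theta=0$, polystable means semisimple. Since $\bR(M)$ is a representation space of the McKay quiver, King's theorem applies to it.

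\begin{theorem}[{\cite[Section 6]{Ki}}] \label{th:king}
An $H_c$-module $(M,B)$ with $\theta(M)=0$ is $\theta$-polystable if and only if $M$ has a $G$-invariant Hermitian metric for which
\begin{equation} \label{eq:moment}
 \sum_a[B(v_a),B(v_a)^*]=\sum_{s\in\cS}\theta(s)\,s.
\end{equation}
Such a metric is unique up to automorphisms of the module.
\end{theorem}

A \emph{constellation} is an $A$-module which is isomorphic to $\C G$ as a $G$-module. Suppose that all $\theta$-semistable constellations are stable. Then they have a fine moduli scheme $\M_\theta$, whose tangent space at $M$ is $\Ext^1_A(M,M)$. We normalize the universal bundle $\cP$ by $\cP^G=\cO$, and write $\cP=\bigoplus_\chi\cP_\chi\otimes\chi$ for its isotypic decomposition. The action of $S(V)^G$ defines a projective morphism $\pi:\M_\theta\to X$, which is an isomorphism over the locus $X_{\rm free}$ of free orbits. The $\Q$-line bundle
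$$L_\theta=\bigotimes_\chi(\det\cP_\chi)^{\theta(\chi)}$$
is $\pi$-ample. For these standard facts see \cite[Sections 4--5]{Ki}, \cite[Sections 2--3]{CI} and \cite[Section 6]{VdB}.

\section{Harmonic modules and hyperk\"ahler rotation}
\label{sec:harmonic}

No assumption on the existence of a resolution is made in this section.

\subsection{The quaternionic structure}

Let $M$ be a unitary $G$-module. For $B\in\bR(M)$ and $F\in\ext^2V^*\otimes\End M$, define
$$B^\dagger(v)=-B(Jv)^*,\qquad F^\dagger(v,w)=F(Jv,Jw)^*.$$
The map $\dagger$ is an antilinear isometry of $\bR(M)$. The definitions give
\begin{equation} \label{eq:dagger}
 B^{\dagger\dagger}=-B,\qquad (BC)^\dagger=-C^\dagger B^\dagger,\qquad \ka_c^\dagger=\ka_{c^*}.
\end{equation}
In particular $[B,B^\dagger]^\dagger=[B,B^\dagger]$, and $B^2=\ka_c$ implies $(B^\dagger)^2=-\ka_{c^*}$. Since $B^\dagger(Jv)=B(v)^*$, we also have
\begin{equation} \label{eq:diagonal}
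 [B,B^\dagger](v,Jv)=[B(v),B(v)^*]+[B(Jv),B(Jv)^*].
\end{equation}

Let $\iota(v)$ denote contraction with $v$. The operator $\Lambda=\sum_i\iota(f_i)\iota(e_i)$ on $\ext^\bullet V^*$ is adjoint to multiplication by $\omega$, so it does not depend on the chosen basis. We have $\Lambda\omega_s=1$. By \eqref{eq:diagonal}, King's equation \eqref{eq:moment} reads
\begin{equation} \label{eq:traced}
 \Lambda\big([B,B^\dagger]-\ka_\theta\big)=0.
\end{equation}

\begin{definition}
Let $c,\theta\in\cc$ with $\theta^*=\theta$. The pair $(M,B)$ is called \emph{$(c,\theta)$-harmonic} if $B^2=\ka_c$ and $[B,B^\dagger]=\ka_\theta$.
\end{definition}

For $z\in\C$ define a real linear isometry of $\bR(M)$ by
$$R_zB=(1+|z|^2)^{-1/2}(B+zB^\dagger).$$
Its inverse is $R_{-z}$. By \eqref{eq:dagger}, it takes $(c,\theta)$-harmonic elements to $(c_z,\theta_z)$-harmonic ones, where
\begin{equation} \label{eq:rotate}
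 c_z=\frac{c+z\theta-z^2c^*}{1+|z|^2},\qquad
 \theta_z=\frac{(1-|z|^2)\,\theta-2\bar zc-2zc^*}{1+|z|^2}.
\end{equation}

\subsection{A trace identity}

For $r>1$ the harmonic equations are overdetermined. The following theorem shows that they nevertheless have many solutions.

\begin{theorem} \label{th:harmonic}
Let $\theta\in\cc_\Q$, and let $(M,B)$ be a $\theta$-polystable $H_c$-module. Assume that $M\cong\C G$ as a $G$-module, or that $\theta=0$. Then $(M,B)$ is $(c,\theta)$-harmonic for the metric of Theorem~\ref{th:king}.
\end{theorem}

\begin{proof}
Put $F=[B,B^\dagger]-\ka_\theta$. Then $F^\dagger=F$, and $\Lambda F=0$ by \eqref{eq:traced}. We first show that
\begin{equation} \label{eq:traceF}
 \tr(F^2)=0\quad\text{in }\ext^4V^*.
\end{equation}

For an element $C$ of odd degree, $2C^4$ is a graded commutator, so $\tr(C^4)=0$. Take $C=B+zB^\dagger$. The coefficient of $z^2$ gives
$$\tr\big([B,B^\dagger]^2\big)=-2\tr\big(B^2(B^\dagger)^2\big)=2\tr(B^2\ka_{c^*}),$$
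and this is zero by Lemma~\ref{lem:reflection}(i). The same lemma gives $\tr([B,B^\dagger]\ka_\theta)=0$. Therefore $\tr(F^2)=\tr(\ka_\theta^2)$. This vanishes if $\theta=0$. If $M\cong\C G$, then $\tr(ss'|M)=0$ unless $s'=s^{-1}$. Since $\omega_{s^{-1}}=\omega_s$, we get
$$\tr(\ka_\theta^2)=|G|\sum_{s\in\cS}\theta(s)\theta(s^{-1})\,\omega_s\wedge\omega_s=0.$$
This proves \eqref{eq:traceF}.

Now write $F=\sum_k\alpha_k\otimes h_k$, where the $h_k$ are Hermitian operators forming an orthonormal basis of $\End M$ for the trace form. Then
$$\alpha_k(Jv,Jw)=\overline{\alpha_k(v,w)},\qquad \Lambda\alpha_k=0,\qquad \sum_k\alpha_k\wedge\alpha_k=0.$$
Let $\alpha$ be any $2$-form satisfying the first of these conditions. The form $\alpha(v,Jw)$ is Hermitian, and the corresponding self-adjoint operator commutes with $J$. So for a suitable choice of the basis $e_i,f_i=Je_i$ we have $\alpha=\sum_i\la_i\,e^i\wedge f^i$ with $\la_i$ real. It follows that
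$$\Lambda^2(\alpha\wedge\alpha)=4\sum_{i<j}\la_i\la_j=2(\Lambda\alpha)^2-2\sum_i\la_i^2.$$
Thus $\Lambda^2(\alpha_k\wedge\alpha_k)\le0$ for every $k$, with equality only if $\alpha_k=0$. The sum of these numbers is zero, so $F=0$.
\end{proof}

\subsection{The Ext groups}

\begin{proposition} \label{prop:hodge}
Let $M$ and $N$ be $(c,\theta)$-harmonic. Let $M_z$ and $N_z$ be the $H_{c_z}$-modules obtained by applying $R_z$. Then $\dim\Ext^k_{H_{c_z}}(M_z,N_z)$ does not depend on $z$.
\end{proposition}

\begin{proof}
Put $d=d_B$ and $d'=d_{B^\dagger}$ on $C^\bullet(M,N)$. By Proposition~\ref{prop:koszul} we have $(d+zd')^2=0$ for all $z$, and the cohomology of $d+zd'$ is the Ext group in question. In particular, with braces denoting anticommutators,
$$d^2=0,\qquad \{d,d'\}=0.$$

Give $\Hom(M,N)$ the Hermitian form $\tr(fg^*)$. Write $\beta(v)f=B_N(v)f-fB_M(v)$, and let $\varepsilon$ denote exterior multiplication. Then
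$$d=\sum_i\varepsilon(e^i)\beta(e_i)+\varepsilon(f^i)\beta(f_i),\qquad
d'=\sum_i-\varepsilon(e^i)\beta(f_i)^*+\varepsilon(f^i)\beta(e_i)^*.$$
These operators, their adjoints and $\Lambda$ commute with $G$, so they all act on $C^\bullet(M,N)$. From $[\Lambda,\varepsilon(e^i)]=\iota(f_i)$ and $[\Lambda,\varepsilon(f^i)]=-\iota(e_i)$ we obtain the K\"ahler identities
$$[\Lambda,d]=d'^*,\qquad [\Lambda,d']=-d^*.$$
Commuting $\Lambda$ with $d^2=0$ gives $\{d,d'^*\}=0$, and hence also $\{d',d^*\}=0$. Commuting $\Lambda$ with $\{d,d'\}=0$ gives $\{d',d'^*\}=\{d,d^*\}$. The Laplacian of $d+zd'$ is therefore $(1+|z|^2)\{d,d^*\}$. Its kernel is isomorphic to the cohomology of $d+zd'$, and does not depend on $z$.
\end{proof}

Let $M=(M,B)$ be a $\theta$-polystable constellation, equipped with the metric of Theorem~\ref{th:king}. Theorem~\ref{th:harmonic} gives $(B+B^\dagger)^2=\ka_\theta$, so
$$M^\sharp:=(M,B+B^\dagger)$$
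is an $H_\theta$-module.

\begin{theorem} \label{th:rotation}
Let $\theta\in\cc_\Q$. The map $M\mapsto M^\sharp$ is a bijection from the isomorphism classes of $\theta$-polystable constellations to the isomorphism classes of semisimple $H_\theta$-modules which are isomorphic to $\C G$ as $G$-modules. For all $k$ we have
$$\dim\Ext^k_A(M,N)=\dim\Ext^k_{H_\theta}(M^\sharp,N^\sharp).$$
\end{theorem}

\begin{proof}
Let $\fN(c,\theta)\subset\bR(\C G)$ be the set of $(c,\theta)$-harmonic elements, and let $K$ be the group of unitary $G$-automorphisms of $\C G$. By Theorems~\ref{th:king} and \ref{th:harmonic}, the first set is $\fN(0,\theta)/K$. After rescaling $V$ by $\sqrt2$, the second is $\fN(\theta/2,0)/K$. By \eqref{eq:rotate}, the $K$-equivariant maps $R_1$ and $R_{-1}$ are inverse bijections between $\fN(0,\theta)$ and $\fN(\theta/2,0)$. The last assertion is Proposition~\ref{prop:hodge}.
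\end{proof}

\begin{remark}
Multiplication by $\omega$ commutes with $d$, so $[\Lambda,d^*]=0$ and $[\Lambda,\{d,d^*\}]=\{d'^*,d^*\}=0$. Thus $\omega$ and $\Lambda$ generate an action of $\mathfrak{sl}_2$ on the kernel of the Laplacian. Taking $\theta=0$ in Theorem~\ref{th:harmonic}, we obtain a hard Lefschetz theorem for all $G$ and $c$. Namely, for any simple $H_c$-modules $M$ and $N$, multiplication by $\omega^k$ is an isomorphism from $\Ext^{r-k}_{H_c}(M,N)$ to $\Ext^{r+k}_{H_c}(M,N)$.
\end{remark}

\section{The moduli space $\M_\theta$ and the McKay equivalence}
\label{sec:moduli}

We write $D^b(A)$ for the bounded derived category of finitely generated $A$-modules.

\begin{theorem} \label{th:moduli}
Let $\theta\in\cc_\Q$, and assume that $\CM_\theta$ is smooth.
\begin{enumerate}
\item[(i)] Every $\theta$-semistable constellation is stable, and $\pi:\M_\theta\to X$ is a projective crepant resolution.
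\item[(ii)] The functor $\cF\mapsto R\G(\M_\theta,\cF\otimes\cP)$ is an equivalence $D^b(\M_\theta)\simeq D^b(A)$. In particular, $\End(\cP)=A$ and $\Ext^{>0}(\cP,\cP)=0$.
\item[(iii)] The manifold $\M_\theta$ has a complete hyperk\"ahler metric. In one of the other complex structures of this metric it is isomorphic to $\CM_\theta$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. Once \eqref{eq:ext} below is known, the argument for (i) and (ii) follows the strategy of \cite{BKR}.

\subsection{Smoothness}

Let $M$ be a $\theta$-polystable constellation. The module $M^\sharp$ has dimension $|G|$, so it is simple by Theorem~\ref{th:EG}. Theorem~\ref{th:rotation} gives $\dim\End_A(M)=1$, so $M$ is stable. Applying this to the direct sum of the stable factors of a semistable constellation, we see that semistability implies stability.

Under the Morita equivalence of Theorem~\ref{th:EG}, simple $H_\theta$-modules correspond to points of the smooth $2r$-dimensional variety $\CM_\theta$. Hence Theorem~\ref{th:rotation} gives, for stable constellations $M$ and $N$,
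\begin{equation} \label{eq:ext}
 \dim\Ext^k_A(M,N)=
 \begin{cases}\binom{2r}{k}&\text{if }M\cong N,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Let $Y$ be the closure of $\pi^{-1}(X_{\rm free})$ in $\M_\theta$. It has dimension $2r$, and by \eqref{eq:ext} so does every tangent space of $\M_\theta$. Therefore $Y$ is a smooth connected component of $\M_\theta$, projective and birational over $X$. We write $M_y$ for the fiber of $\cP$ at $y\in Y$.

\subsection{The diagonal}

Define $\Phi:D^b(Y)\to D^b(A)$ by $\Phi(\cF)=R\G(Y,\cF\otimes\cP)$, so that $\Phi(\cO_y)=M_y$. Its left adjoint is $\Psi(N)=\cP^\vee\otimes^L_AN$. The composite $\Psi\Phi$ is the integral functor with kernel
$$\cK=p_1^*\cP^\vee\otimes^L_Ap_2^*\cP$$
on $Y\times Y$. The counit is induced by the evaluation map $\cK\to\cO_\Delta$.

The Koszul resolution represents $\cK$ by the complex of vector bundles with terms $(p_1^*\cP^\vee\otimes\ext^kV\otimes p_2^*\cP)^G$, $0\le k\le 2r$. The derived fiber of $\cK$ at $(y,y')$ is dual to $R\Hom_A(M_{y'},M_y)$. By \eqref{eq:ext}, the complex is exact off the diagonal, which has codimension $2r$. Its length is also $2r$. The acyclicity lemma of Peskine and Szpiro \cite{PS} then shows that $\cK$ is a resolution of a Cohen-Macaulay sheaf $\mathcal H$ with support $\Delta$.

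Evaluation gives a surjection $\mathcal H\to\cO_\Delta$. It is an isomorphism over $X_{\rm free}$, where $A$ is an Azumaya algebra split by $\cP$. A Cohen-Macaulay sheaf has no embedded components, so the surjection is an isomorphism. Thus $\cK\cong\cO_\Delta$ and $\Phi$ is fully faithful.

Since $\ext^{2r}V$ is the trivial $G$-module, the dual of the complex $\cK$ is isomorphic to $\cK[-2r]$ with the two factors of $Y\times Y$ interchanged. The dual of $\cO_\Delta$ is $\Delta_*\omega_Y^{-1}[-2r]$. Hence the canonical bundle $\omega_Y$ is trivial. A trivializing section restricts on $X_{\rm free}$ to a constant multiple of $\omega^r$, because $X\setminus X_{\rm free}$ has codimension at least $2$. So $Y\to X$ is crepant.

\subsection{The equivalence}

Let $S$ be a simple $A$-module. Consider the triangle
$$N\to S\to\Phi\Psi(S)\to N[1].$$
Here $\Psi(N)=0$, and $N$ has finite-dimensional cohomology. Adjunction gives $\Hom^\bullet(N,\Phi(\cF))=0$ for all $\cF$. Serre duality on $[V/G]$, whose canonical bundle is trivial, then gives $\Hom^\bullet(\Phi(\cF),N)=0$. Thus the triangle splits, and $S$ lies either in the image of $\Phi$ or in the kernel of $\Psi$. The same two vanishings show that there are no extensions between simple modules of different kinds.

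The simple modules supported on the orbit of $x\in V$ are induced from the irreducible representations of the stabilizer $G_x$. They are linked by nonzero $\Ext^1$ groups, because the McKay graph of the faithful $G_x$-module $V$ is connected. So they are all of the same kind. They do not all lie in the kernel of $\Psi$, since $\Psi(M_y)=\cO_y$ for a point $y\in Y$ over this orbit. Therefore every simple module lies in the image of $\Phi$.

If now $\Psi(N)=0$, then $\Hom^\bullet(N,S)=0$ for all simple $S$, and so $N=0$. Applying this to the cone of the unit, we conclude that $\Phi$ is an equivalence. In particular $R\Hom(\cP,\cP)=\Phi\Psi(A)=A$.

Finally, a stable constellation $M$ outside $Y$ would satisfy $\Ext^\bullet(M,M_y)=0$ for all $y\in Y$, by \eqref{eq:ext}. This would give $\Psi(M)=0$, which is impossible. Hence $Y=\M_\theta$, and (i) and (ii) are proved.

\subsection{The metric}

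Put $\fN=\fN(0,\theta)$ and $\bar K=K/U(1)$. The stable solutions of $B^2=0$ form a smooth complex submanifold of $\bR(\C G)$, since they form a principal bundle over $\M_\theta$. The group $\bar K$ acts freely on this submanifold. By Theorem~\ref{th:harmonic}, $\fN$ is a level set of the moment map. So $\fN$ is a smooth submanifold of $\bR(\C G)$, and the quotient metric on $\fN/\bar K=\M_\theta$ is K\"ahler. It is complete because $\fN$ is closed in a Euclidean space and $\bar K$ is compact.

For $|z|=1$ the isometry $R_z$ takes $\fN$ onto $\fN(z\theta/2,0)$. By Theorem~\ref{th:EG}, the $H_{z\theta/2}$-module structures on $\C G$ are all simple, and their moduli space is the smooth variety $\CM_{z\theta/2}\cong\CM_\theta$. The preceding argument shows that the same metric on $\fN/\bar K$ is K\"ahler for a complex structure in which $\fN/\bar K\cong\CM_\theta$. This complex structure is induced on the horizontal tangent spaces by the operator
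$$R_z^{-1}\circ i\circ R_z:\ B\mapsto izB^\dagger.$$
The three operators $B\mapsto iB$, $B\mapsto iB^\dagger$ and $B\mapsto-B^\dagger$ anticommute pairwise. The metric is K\"ahler for all three, so it is hyperk\"ahler. This completes the proof of Theorem~\ref{th:moduli}. \qed

\begin{remark}
For $r=1$ this is the construction of Kronheimer \cite{Kr}. Part (i) gives an explicit form of the converse to Theorem~\ref{th:GK}, which was obtained by Namikawa \cite{Na} using Poisson deformations. Note that $\theta$ is only required to be generic in $\cc_\Q$. It may lie on the numerical walls in the space of all stability parameters, whose dimension is usually much larger.
\end{remark}

\section{Crepant resolutions and symplectic orbifolds}
\label{sec:orbifold}

\subsection{The strata of codimension two}

Let $\pi:Y\to X=V/G$ be a projective crepant resolution. We regard $S(V)$ as a coherent sheaf on $X$, and define
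$$\cP_Y=\big(\pi^*S(V)\big)^{\vee\vee}.$$
This is a reflexive sheaf of rank $|G|$ on $Y$, with an action of $A$. We recall two known facts.

\smallskip
(a) The exceptional divisors of $Y$ are the crepant exceptional divisors over $X$. They are in bijection with the conjugacy classes in $\cS$, and each of them maps onto the image of some $V^P$ \cite{IR, Ka1}.

\smallskip
(b) Over the image of a general point of $V^P$, the resolution is \'etale locally the product of $V^P$ with the minimal resolution of $(V/V^P)/P$. The fiber is a tree of rational curves $C_{P,\rho}$, indexed by the nontrivial irreducible $P$-modules. Near this fiber, $\pi^*S(V)$ modulo torsion is $\Ind_P^G(\bigoplus_\rho\mathcal R_\rho\otimes\rho)$, where $\rho$ runs over all irreducible $P$-modules, $\mathcal R_\rho$ is locally free, and $\deg(\mathcal R_\rho|_{C_{P,\sigma}})=\delta_{\rho\sigma}$ \cite{GV, AV}.

\smallskip
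For $L\in\Pic(Y)_\Q$, define $\vartheta(L)\in\cc_\Q$ by
\begin{equation} \label{eq:degree}
 [G:P]\;\vartheta(L)_P(\rho)=L\cdot C_{P,\rho}.
\end{equation}
The class group of $X$ is finite, so the exceptional divisors span $\Pic(Y)_\Q$. The intersection form on each tree in (b) is negative definite. Hence these divisors form a basis and $\vartheta$ is injective. By (a), $\vartheta$ is an isomorphism $\Pic(Y)_\Q\to\cc_\Q$. It maps the $\pi$-ample cone onto a nonempty open subset of $\cc^+$.

\subsection{All resolutions are moduli spaces}

\begin{theorem} \label{th:all}
Let $Y$ be a projective crepant resolution of $V/G$. There are $\theta\in\cc^+$, with $\CM_\theta$ smooth, and an isomorphism $Y\cong\M_\theta$ over $X$ which identifies $\cP_Y$ with the universal bundle. In particular $\cP_Y$ is locally free, and $R\G(Y,-\otimes\cP_Y)$ is an equivalence $D^b(Y)\simeq D^b(A)$.
\end{theorem}

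\begin{proof}
A nonempty open subset of $\cc_\Q$ is Zariski dense in $\cc$. By Theorem~\ref{th:GK} we can therefore choose a $\pi$-ample $L\in\Pic(Y)_\Q$ such that $\CM_\theta$ is smooth for $\theta=\vartheta(L)\in\cc^+$. By Theorem~\ref{th:moduli}, $Y'=\M_\theta$ is a projective crepant resolution $\pi':Y'\to X$.

We first identify its universal bundle $\cP$. Let $x$ be a general point of $V^P$, and let $M\in Y'$ be supported on the orbit of $x$. Then $M=\Ind_P^GM_x$, where $M_x$ is the summand supported at $x$. Since $M$ is a flat limit of free orbits, $M_x\cong\C P$ as a $P$-module. Let $W\subset M_x$ be the submodule generated by the $P$-invariants. If $W\ne M_x$, then $M_x/W$ contains only nontrivial irreducible $P$-modules, and \eqref{eq:induce} gives
$$\theta(\Ind_P^GW)=-[G:P]\,\theta_P(M_x/W)<0.$$
This contradicts stability. So $M$ is generated by $M^G$.

The inclusion $\cO=\cP^G\subset\cP$ defines an $A$-linear map $\pi'^*S(V)\to\cP$, which is an isomorphism over $X_{\rm free}$. We have just seen that it is surjective over the general points of the strata of codimension two. By (a) it is surjective outside a subset of codimension at least two in $Y'$. Hence $\cP=\cP_{Y'}$.

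Now (b) and \eqref{eq:induce} give
$$L_\theta\cdot C_{P,\rho}=\sum_\chi\theta(\chi)\,[\Ind_P^G\rho:\chi]=[G:P]\,\theta_P(\rho),$$
that is, $\vartheta(L_\theta)=\theta$. By (a) and (b), the birational map $Y\dashrightarrow Y'$ is an isomorphism in codimension one, and it matches the curves $C_{P,\rho}$. It therefore takes $L$ to $L_\theta$. Both are ample over $X$, so $Y$ and $Y'$ are the Proj of the same graded algebra.
\end{proof}

\begin{remark}
The comparison of ample cones follows Craw and Ishii \cite{CI}. For wreath products, Bellamy and Craw \cite{BC} used such a comparison to show that all projective crepant resolutions are quiver varieties. The bundles with the properties in Theorem~\ref{th:moduli}(ii) on these quiver varieties were classified by Losev \cite{Lo}, who also used the strata of codimension two. What we need below is that, for every $G$ and $Y$, the particular sheaf $\cP_Y$ has these properties.
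\end{remark}

\begin{lemma} \label{lem:descent}
Let $R$ be the henselization of $X=V/G$ at the origin. Every projective crepant resolution $Y_R$ of $\Spec R$ is the base change of a projective crepant resolution of $X$.
\end{lemma}

\begin{proof}
Discrepancies are preserved by \'etale base change. So the exceptional divisors of $Y_R$ are the components of the pullbacks of the crepant exceptional divisors $D$ over $X$. Each $D$ appears on the minimal resolution along the strata of codimension two, and is stable under dilations. Positive dilations show that the part of the smooth locus of $D$ lying over a small ball around the origin is connected. Hence $D$ remains irreducible over $R$.

The class group of $R$ is killed by $|G|$. Thus some ample line bundle on $Y_R$ has the form $\cO(-\sum a_DD)$. Let $I_k\subset S(V)^G$ be the graded ideal of functions vanishing to order at least $ka_D$ along every $D$. Then $Y_R=\Proj\bigoplus_kI_kR$, and the algebra $\bigoplus_kI_kR$ is finitely generated over $R$. By the graded Nakayama lemma, $\bigoplus_kI_k$ is finitely generated over $S(V)^G$. Put $Y=\Proj\bigoplus_kI_k$. Its base change is $Y_R$, so it is smooth and crepant over a neighborhood of the origin. Dilations act on $Y$, so it is smooth and crepant everywhere.
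\end{proof}

\subsection{The global equivalence}

By an \emph{orbifold} we mean a smooth separated irreducible Deligne-Mumford stack $\cX$ of finite type over $\C$ with trivial generic stabilizer, whose coarse space is a variety. We say that $\cX$ has \emph{symplectic stabilizers} if each stabilizer preserves a symplectic form on the tangent space. This holds when $\cX$ has a holomorphic symplectic form, but a global form is not required. From now on $X$ denotes the coarse space of $\cX$.

Let $\pi:Y\to X$ be a resolution, and put $Z=(Y\times_X\cX)_{\rm red}$, with projections $q:Z\to Y$ and $t:Z\to\cX$. \'Etale locally on $X$ we have $\cX=[W/G]$. The group $G$ acts transitively on the fibers of the finite map $Y\times_XW\to Y$, so every component of $Y\times_XW$ dominates $Y$. Thus $\cO_Z$ is torsion free over $Y$, and it is flat over an open set whose complement has codimension at least two. Let $j$ be the inclusion into $Z$ of the preimage of this open set, and define
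$$\cP_{Y,\cX}=j_*j^*\cO_Z.$$
In a chart, this is the reflexive hull over $Y$ of the pullback of $\cO_W$. In particular it is coherent, its formation commutes with \'etale base change on $X$, and for $\cX=[V/G]$ it is $\cP_Y$.

\begin{theorem} \label{th:global}
Let $\cX$ be an orbifold with symplectic stabilizers, and let $Y\to X$ be any projective crepant resolution of its coarse space. Then $\cP_{Y,\cX}$ is flat over $Y$, and the functor
$$\Phi:D^b(Y)\longrightarrow D^b(\cX),\qquad \cF\mapsto Rt_*\big(Lq^*\cF\otimes^L\cP_{Y,\cX}\big),$$
is an equivalence.
\end{theorem}

\begin{proof}
The morphism $t$ is representable and projective. Grothendieck duality gives a right adjoint
$$\mathcal G\mapsto q_*R\mathcal Hom(\cP_{Y,\cX},t^!\mathcal G)$$
of $\Phi$, with values a priori in bounded below complexes. Both functors, as well as the unit and the counit, commute with \'etale base change on $X$. Flatness, boundedness, and the invertibility of the unit and counit can thus be checked \'etale locally on $X$.

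Let $x$ be a point of $\cX$, with tangent space $V$ and stabilizer $G\subset Sp(V)$. There are an affine \'etale neighborhood $U$ of $x$ in $X$ and an \'etale map $U\to V/G$, sending $x$ to the origin, such that
$$\cX\times_XU\cong[V/G]\times_{V/G}U.$$
By Lemma~\ref{lem:descent}, after passing to a smaller \'etale neighborhood we have $Y\times_XU\cong Y_0\times_{V/G}U$ for a projective crepant resolution $Y_0$ of $V/G$. Over $U$ the kernel $\cP_{Y,\cX}$ is then the pullback of $\cP_{Y_0}$.

By Theorem~\ref{th:all}, $\cP_{Y_0}$ is locally free. By the proof of Theorem~\ref{th:moduli}, it satisfies $R\Hom(\cP_{Y_0},\cP_{Y_0})=A$ and $\cK\cong\cO_\Delta$. These identities say that the corresponding functor is an equivalence, and they are preserved by the \'etale base change $U\to V/G$. So $\Phi$ is an equivalence over $U$, and the theorem follows.
\end{proof}

\begin{corollary}
Let a finite group $G$ act faithfully and symplectically on a smooth irreducible quasi-projective holomorphic symplectic variety $W$. Every projective symplectic resolution $Y$ of $W/G$ satisfies $D^b(Y)\simeq D^b_G(W)$. In particular, any two such resolutions are derived equivalent.
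\end{corollary}

\section{Applications: wreath products and Hilbert schemes}
\label{sec:applications}

\subsection{Resolutions of wreath product orbifolds}

Let a finite group $\G$ act faithfully on a smooth irreducible quasi-projective surface $S$, with $\G_x\subset SL(T_xS)$ for all $x$. The stabilizers of $\Gn$ on $S^n$ are products of wreath products of the groups $\G_x$, so they are symplectic. Theorem~\ref{th:global} gives the following.

\begin{corollary} \label{cor:wreath}
Every projective crepant resolution $Y_n$ of $S^n/\Gn$ satisfies $D^b(Y_n)\simeq D^b_{\Gn}(S^n)$.
\end{corollary}

For the Hilbert scheme of the minimal resolution of $S/\G$, such an equivalence follows from \cite{BKR, Ha}. Corollary~\ref{cor:wreath} covers all other projective crepant resolutions as well. When $S=\C^2$ it identifies $\bigoplus_nK_0(Y_n)\otimes\C$, for any choice of the $Y_n$, with the Fock space on which the $\mathcal W_{1+\infty}$ algebra of \cite{Wa3} acts.

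In this case the operators of \cite{Wa3} also describe the stability conditions. Let $\xi_1,\dots,\xi_n$ be the Jucys-Murphy elements of $\Gn$. For a class function $\alpha$ on $\G$, let $\alpha^{(i)}$ be its copy in the group algebra of the $i$-th factor. For $n\ge2$, the symplectic reflections in $\Gn$ are the conjugates of a transposition and the nontrivial elements of the factors. The elements of $\cc$ are therefore the class functions
$$\theta=k\sum_{i=1}^n\xi_i+\sum_{i=1}^n\alpha^{(i)},\qquad k\in\C,\quad\alpha(1)=0.$$
By Theorem~\ref{th:all}, every projective crepant resolution of $\C^{2n}/\Gn$ is the moduli space of constellations which are stable for one of these class functions.

\subsection{The isospectral Hilbert scheme}

We conclude by showing how the harmonic equations recover Haiman's theorem. Let $G=S_n$, $n\ge2$, act on $V=\C^n\otimes\C^2$.

\begin{theorem}[Haiman \cite{Ha}]
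The reduced fiber product of $\Hilb^n(\C^2)$ and $V$ over $V/S_n$ is flat of degree $n!$ over $\Hilb^n(\C^2)$.
\end{theorem}

\begin{proof}
The Hilbert-Chow morphism is a projective crepant resolution. The cone $\cc^+$ is the ray through the function $\theta$ with value $-1$ on transpositions. So $\Hilb^n(\C^2)=\M_\theta$ by Theorem~\ref{th:all}.

It suffices to show that $\pi^*S(V)\to\cP$ is surjective. Indeed, $\cP$ is then the quotient of $\pi^*S(V)$ by its torsion, which is the structure sheaf of the reduced fiber product. The locus where surjectivity fails is closed and stable under dilations. As $\pi$ is proper, we need only show that a stable constellation $(M,B)$ supported at the origin is generated by $M^G$.

Give $M$ its harmonic metric, and let $U=\bigcap_v\ker B(v)^*$. This is the orthogonal complement of $V\cdot M$, so it generates $M$ by Nakayama's lemma. For $m\in U$ and $v\in V$, the equation $[B,B^\dagger]=\ka_\theta$ and \eqref{eq:diagonal} give
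$$\sum_{s\in\cS}|p_sv|^2\,\langle sm,m\rangle=|B(v)m|^2+|B(Jv)m|^2\ge0.$$
Take $v=(1^k,0^{n-k})\otimes u$ with $0\ne u\in\C^2$. We find that
$$T_k=\sum_{i\le k<j}(i\,j)$$
is positive semidefinite on $U$, for $1\le k<n$.

Suppose that $U$ contains the irreducible module $S^\la$, with $k=\la_1<n$. Its restriction to $S_k\times S_{n-k}$ contains $S^{(k)}\otimes S^\mu$, where $\mu=(\la_2,\la_3,\dots)$. The sum of the Jucys-Murphy elements of a symmetric group acts on an irreducible module by the sum of the contents of its diagram. Hence $T_k$ acts on $S^{(k)}\otimes S^\mu$ by the content sum of $\la$ minus the content sums of $(k)$ and $\mu$. This number is $-(n-k)<0$, a contradiction. Therefore $U\subset M^G$, as required.
\end{proof}

\end{document}
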